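\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\renewcommand{\thetheorem}{\thesection.\Alph{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\wri}{wr}

\begin{document}
\title[Quasipositivity and Conway mutation]{Quasipositivity, Conway mutation,\\ and sliceness of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Conway mutant of a quasipositive knot is quasipositive and has the same smooth slice genus. The proof comes with a splitting theorem: any sphere transverse to a quasipositive link cuts it into two tangles whose closures by a common trivial tangle are quasipositive. Finally, we show that the conjectural characterization of quasipositive knots by equality in the slice-Bennequin inequality is equivalent to its seemingly stronger version for braids.
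\end{abstract}
\maketitle

\section{Quasipositive links and the slice-Bennequin inequality}

In~\cite{Ru1} Lee Rudolph singled out the \emph{quasipositive} braids, that is, the products of conjugates of the standard generators $\sigma_i$. Their closures are called quasipositive links. We rely on three facts about them.

\begin{theorem}\label{known}
Let $D\subset\C$ be the closed unit disk.
\begin{enumerate}
\item \textup{(Rudolph~\cite{Ru1})} Every quasipositive closed braid in $\partial D\times\C$ is isotopic, through closed braids, to the boundary of a smooth compact complex curve in $D\times\C$.
\item \textup{(Boileau--Orevkov~\cite{BO})} Let $F$ be a properly embedded symplectic surface in the round $4$-ball, bounded by a positively transverse link $T$. Then $T$ is transversely isotopic to the closure of a quasipositive braid, and its self-linking number is $-\chi(F)$.
\item \textup{(Orevkov~\cite{Or1}, with~\cite{OS})} If the closures of two braids are transversely isotopic and one braid is quasipositive, then so is the other.
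\end{enumerate}
\end{theorem}

For an oriented link $L$, let $\chi_s(L)$ be the maximum of $\chi(F)$ over smooth oriented surfaces $F\subset B^4$ with boundary $L$ and no closed components. Thus $\chi_s=1-2g_s$ for a knot of slice genus $g_s$. If $\beta$ has $k$ strands and writhe $\wri(\beta)$, the slice-Bennequin inequality~\cite{Ru3} reads
\begin{equation}\label{sb}
\chi_s(\widehat\beta)\le k-\wri(\beta).
\end{equation}
We call $\beta$ \emph{sharp} if equality holds. Quasipositive braids are sharp, and the bound is attained by a ribbon surface~\cite{Ru2}. Shumakovitch~\cite{Sh} deduced~\eqref{sb} from the Rasmussen invariant. He also used this invariant to show that many non-slice knots with Alexander polynomial $1$ are not quasipositive.

Such tests are numerical. We are going to establish a structural property of quasipositive links.

\begin{theorem}\label{split}
Let $L$ be a quasipositive link. Let a sphere $S\subset S^3$ meet $L$ transversally in $2m$ points and cut it into tangles $t_1$ and $t_2$. Then $(S,S\cap L)$ bounds a ball with a trivial $m$-string tangle $\tau$ such that both links $L_i=t_i\cup\tau$ are quasipositive, and
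\begin{equation}\label{add}
\chi_s(L)=\chi_s(L_1)+\chi_s(L_2)-m.
\end{equation}
\end{theorem}

Here $L_i$ and its ambient $3$-sphere take their orientations from $t_i$ and the ball containing it.

When $m=2$, a \emph{Conway mutant} of $L$ is obtained by regluing $t_1$ by one of the three standard half-turns of the sphere with four marked points. All strands of $t_1$ are reversed if this is needed to match orientations. Mutation can destroy sliceness~\cite{KL}, even for knots with Alexander polynomial $1$: the Kinoshita--Terasaka knot is slice and the Conway knot is not~\cite{Pi}. Our main result rules this out for quasipositive knots.

\begin{theorem}\label{mut}
Every Conway mutant $L'$ of a quasipositive link $L$ is quasipositive, and $\chi_s(L')=\chi_s(L)$.
\end{theorem}

The two theorems are proved in sections~\ref{cut} and~\ref{mutation}. In section~\ref{sharp} we turn to the question of whether sharpness implies quasipositivity.

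We use coordinates $z=re^{i\theta}$ and $w=x+iy$ on $D\times\C$, and regard $\partial D\times\C$ as the complement of the braid axis in $S^3$. Put
\[
\omega_\varepsilon=r\,dr\wedge d\theta+\varepsilon\,dx\wedge dy .
\]

\begin{definition}
Let $F$ be a compact oriented surface, properly embedded in $D\times\C$ and transverse to the boundary. It is \emph{admissible} if $\omega_\varepsilon|_F>0$ for some $\varepsilon>0$, and $\theta$ is non-decreasing and non-constant along each component of $\partial F$.
\end{definition}

A $C^1$-small perturbation of an admissible surface makes $d\theta$ strictly positive on the boundary, which thus becomes a closed braid.

\begin{lemma}\label{adm}
If $F$ is admissible, then this closed braid is quasipositive and $\chi_s(\partial F)=\chi(F)$.
\end{lemma}
\begin{proof}
After the perturbation, $F$ is near its boundary a union of graphs $w=w(r,\theta)$, oriented by $dr\wedge d\theta$. On such a graph
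\[
\omega_\varepsilon(\partial_r,\partial_\theta)=r+\varepsilon(x_ry_\theta-x_\theta y_r).
\]
Extend the graphs over $r\ge1$ with $w_r=0$. The displayed quantity is affine in $w_r$ and positive on both sides of the corner. Hence the corner can be smoothed keeping the surface symplectic.

Rescale $w$ so that $\omega_\varepsilon$ becomes the standard form. A large round sphere then meets the extended surface in the transverse closure of our braid. By Theorem~\ref{known}(2) and~(3), this braid $\beta$ is quasipositive and $\chi(F)=k-\wri(\beta)$, where $k$ is its number of strands. The latter number is $\chi_s(\widehat\beta)$.
\end{proof}

\begin{remark}
For $m=0$ and $m=1$, Theorem~\ref{split} recovers the theorem of Orevkov~\cite{Or2} that split and connected summands of a quasipositive link are quasipositive. This is the closest earlier work. We owe to it the idea of filling the sphere by holomorphic disks, a method that goes back to Bishop, Bedford--Gaveau, Gromov, and Eliashberg~\cite{El1}. For $m\ge2$ the filling can meet the curve in a non-trivial braid, and the task is to move this braid without losing positivity. To our knowledge, Theorem~\ref{split} for $m\ge2$ and Theorem~\ref{mut} are new.
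\end{remark}

\section{Cutting a complex curve along a ball}\label{cut}

Let $W=\{x=0\}\subset D\times\C$. The annulus $\partial W$, together with two points of the braid axis, is a sphere $S_0\subset S^3$. We say that a closed braid crosses $\partial W$ \emph{to the right} or \emph{to the left} according to whether $dx/d\theta$ is positive or negative there. We first bring an arbitrary sphere into the position $S_0$.

\begin{lemma}\label{position}
Let $L$ and $S$ be as in Theorem~\ref{split}. Choose $2m$ distinct angles and divide them into two groups of $m$. Then the pair $(L,S)$ is isotopic to $(\widehat\beta,S_0)$, where $\beta$ is a quasipositive braid that crosses $\partial W$ to the right at the angles of the first group and to the left at those of the second.
\end{lemma}
\begin{proof}
Represent $L$ by the transverse closure $T$ of a quasipositive braid. Identify the standard contact sphere minus a point with $(\R^3,\,d\zeta+\varrho^2d\theta)$, and put $w=\zeta+i\log\varrho$. Then $S_0$ is the closure of the plane $\zeta=0$. It is a convex sphere in the sense of Giroux~\cite{Gi}, and the regular leaves of its characteristic foliation are the rays $\theta=\mathrm{const}$.

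Near each point of $T\cap S$ take a Darboux chart of the same form in which $T$ is the $\zeta$-axis, and isotope $S$ to be horizontal there. After a small perturbation elsewhere $S$ is convex, with a transverse contact vector field equal to $\pm\partial_\zeta$ near these points. Multiply its contact Hamiltonian by a bump function of the flow time. The new field is still tangent to $T$. It sweeps out a neighborhood $S\times\R$ in which the contact structure is $\R$-invariant and $T$ is a union of lines $\{p_j\}\times\R$. By tightness, the positive and negative regions of $S$ are disks. Each contains $m$ of the points $p_j$.

By Giroux's flexibility theorem, $S\times\R$ contains a graph $S'$ over $S$ whose characteristic foliation is diffeomorphic to that of $S_0$. Fix such a diffeomorphism. Every regular leaf passes over both regions. A curve $(p(t),t)$ is transverse to the contact structure if $p(t)$ moves slowly within a compact part of one region. So we can isotope $T$ transversely, keeping it vertical over an interval of $t$ that contains both $S$ and $S'$, and move the points $p_j$ to any positions in their regions. Choose the positions so that $T$ meets $S'$ on the leaves that correspond to the prescribed angles.

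By Eliashberg's uniqueness theorem for tight balls~\cite{El2}, the identification of $S'$ with $S_0$ extends to a contactomorphism of $S^3$. By the same paper, this contactomorphism is contact isotopic to the identity. We may therefore assume that $S=S_0$ and that the intersection points lie at the required angles.

It remains to make $T$ a closed braid. Where $T$ crosses the plane with $d\zeta<0$, transversality already gives $d\theta>0$. Where it crosses with $d\zeta>0$, add to $\theta$ a $C^0$-small function of $\zeta$ that vanishes at $0$, has a large positive derivative there, and has at worst a slightly negative derivative elsewhere. This is a transverse isotopy, after which $d\theta>0$ near all intersection points.

Now apply Bennequin's braiding procedure~\cite{Be,OS}. It pulls the arcs with $d\theta\le0$ across the axis, within a small neighborhood of the horizontal segments joining them to the axis. These arcs miss the plane $\zeta=0$, so $T\cap S_0$ is unchanged. The resulting braid is quasipositive by Theorem~\ref{known}(3).
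\end{proof}

Our analytic tool is the solution of the non-linear Riemann--Hilbert problem.

\begin{theorem}[{Forstneri\v c~\cite[Theorem~1]{Fo}}]\label{rh}
Let $Y_z$, $z\in\partial D$, be a smooth family of smooth Jordan curves in $\C$ that enclose a common point. Then there is a smooth map $f\colon D\times S^1\to\C$ such that each $f(\cdot,t)$ is holomorphic inside $D$, and each $f(z,\cdot)$ is an embedding, with image $Y_z$ when $|z|=1$. Over the open disk, the union $\Sigma$ of the graphs of the functions $f(\cdot,t)$ is the boundary of the polynomial hull of the torus $\bigcup_z\{z\}\times Y_z$.
\end{theorem}

\begin{definition}
A \emph{monotone tangle} is a union of $m$ disjoint arcs in $W$ of the form $z=z_j(y)$, $-1\le y\le1$, each properly embedded and transverse to $\partial W$. Isotopies of monotone tangles keep the endpoints fixed.
\end{definition}

A monotone tangle is a braid in a ball, so it is trivial as a tangle.

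\begin{lemma}\label{wall}
Let $\widehat\beta$ be as in Lemma~\ref{position}. There is a compact oriented surface $F$, properly embedded in $D\times\C$, with the following properties.
\begin{enumerate}
\item $\partial F$ is isotopic to $\widehat\beta$ through closed braids that cross $\partial W$ transversally, at the same angles as $\widehat\beta$.
\item $r\,dr\wedge d\theta$ is positive on $F$, except at finitely many interior points, where it vanishes and $dx\wedge dy$ is positive.
\item $dx\wedge dy$ is positive on $F$ at all points of $F\cap W$.
\item $F\cap W$ is a monotone tangle. Its lower ends are the points where $\partial F$ crosses to the right.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_0$ be the complex curve given by Theorem~\ref{known}(1). A compactly supported, fiber-preserving isotopy of $\partial D\times\C$ takes $\widehat\beta$ to $\partial F_0$. It takes the line $i\R$ in the fiber over $z$ to a line $\ell_z$. Choose $R$ so that $F_0$ and the support of the isotopy lie in $\{|w|<R\}$.

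Close up the arcs $\ell_z\cap\{|w|\le R\}$ to smooth Jordan curves $Y_z$ by one fixed arc in $\{R\le|w|\le2R,\ x\le0\}$. Choose it to contain an arc $A$ of the circle $|w|=2R$. All the $Y_z$ enclose a common point near $A$, so Theorem~\ref{rh} applies. The hull lies in $\{|w|\le2R\}$ and, by the maximum principle, contains the disks $D\times\{a\}$ with $a\in A$. Hence these disks lie in $\Sigma$. A complex curve in $\Sigma$ is tangent to the foliation by graphs, so these disks are among the graphs.

Delete the disks over a subarc in the interior of $A$. Continue the two loose ends to infinity by constant disks over two disjoint rays in $\{|w|\ge2R\}$. We obtain a smooth map $g\colon D\times\R\to\C$ that is holomorphic in $z$ and independent of $z$ for large $|y|$, and such that each $g(z,\cdot)$ is a proper embedding. For $|z|=1$ its image differs from $\ell_z$ by a fixed isotopy supported away from $\partial F_0$. We orient it like $\ell_z$.

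Perturb $F_0$ by the map $(z,w)\mapsto(z,w+a+bz)$. A point $p\in F_0$ with vertical tangent cannot become a point of tangency with a graph. Any other point $p=(z,w)$ becomes a point of tangency with the graph of $g(\cdot,y)$ only if
\[
b=\partial_zg(z,y)-\frac{dw}{dz}(p),\qquad a=g(z,y)-w-bz .
\]
The pairs $(p,y)$ form a $3$-manifold, so these values of $(a,b)$ have measure zero in $\C^2$. After a small generic perturbation, $F_0$ therefore meets all the graphs transversally. The intersections are positive, since both curves are complex.

As $D$ is contractible, there is a smooth family of orientation-preserving diffeomorphisms $\Phi_z$ of $\C$, $z\in D$, with $\Phi_z(g(z,y))=iy$. Let $F$ be the image of $F_0$ under $(z,w)\mapsto(z,\Phi_z(w))$. Property~(2) holds for $F_0$ and survives this map. Property~(3) says that $F$ meets the disks $D\times\{iy\}$ transversally and positively, which we have arranged. The perturbation has moved the crossing angles slightly, and we restore them by a diffeomorphism of $D$ close to the identity. Then~(1) holds, because the orientation-preserving diffeomorphisms of $\C$ that preserve the oriented line $i\R$ form a contractible group.

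By~(3), $F\cap W$ is a compact $1$-manifold on which $y$ has no critical points. So it consists of $m$ arcs. At an endpoint write $F$ as a graph $w(r,\theta)$. Property~(3) says that
\begin{equation}\label{jac}
x_ry_\theta-x_\theta y_r>0 .
\end{equation}
The vector $-x_\theta\partial_r+x_r\partial_\theta$ is tangent to $F\cap W$, and $y$ increases along it by~\eqref{jac}. It points inward exactly when $x_\theta>0$. Hence the lower ends are the crossings to the right.

Finally, we level the ends. Extend $F$ over $1\le r\le2$ by the graphs $w(1,\theta)+i(r-1)c(\theta)$, where $c$ is a smooth real function. Choose its values at the crossing angles so that at $r=2$ all lower ends have height $-C$ and all upper ends have height $C$, for a large $C$. Then $c$ and $x_\theta$ have opposite signs at each crossing, so~\eqref{jac} holds on the new part of $F\cap W$. This inequality is linear in $w_r$, so it persists when the corner is smoothed. Rescale $z$ and $y$.
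\end{proof}

The next lemma lets us move the tangle $F\cap W$ at will.

\begin{lemma}\label{neck}
Let $F$ be as in Lemma~\ref{wall}, and let $\tau$ be a monotone tangle isotopic to $F\cap W$. Then there is an admissible surface $F_\tau$, diffeomorphic to $F$, whose part over $|x|\le1$ is the product $\tau\times[-1,1]$ oriented by $dx\wedge dy$. Its boundary is obtained by pulling the two halves of $\partial F$ apart and joining them by segments parallel to the $x$-axis.
\end{lemma}
\begin{proof}
By property~(2) and compactness, $\omega_\varepsilon|_F>0$ for some $\varepsilon>0$, which we fix. By~(3), there is $\delta>0$ such that over $|x|\le\delta$ the surface is locally a graph $z=h(x,y)$ oriented by $dx\wedge dy$. By~(2), the Jacobian of $h$ is non-negative.

Let $N$ be large. Take a smooth function $\psi\colon\R\to\R$ that vanishes on $[-N-1,N+1]$, has positive derivative elsewhere, and has derivative $1$ where $|\psi|\ge\delta$. Put
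\[
F'=\{(z,x+iy):(z,\psi(x)+iy)\in F\}.
\]
Where $|\psi|\ge\delta$, this is a translate of $F$. Elsewhere it is locally the graph of $h(\psi(x),y)$, whose Jacobian is again non-negative. So $\omega_\varepsilon|_{F'}>0$. Over $|x|\le N+1$ the surface $F'$ is the product of $F\cap W$ with an interval, and $\theta$ is constant on the new segments of the boundary.

Let $\tau^t$ be an isotopy of monotone tangles that equals $\tau$ for $t\le0$ and $F\cap W$ for $t\ge1$. For $|x|\le N+1$ replace the slice of $F'$ at $x$ by $\tau^{(|x|-1)/N}$. This does not change the boundary. The new part is a union of graphs over the $(x,y)$-plane with Jacobian $O(1/N)$, so there
\[
\omega_\varepsilon=\bigl(\varepsilon+O(1/N)\bigr)\,dx\wedge dy .
\]
This is positive when $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{split}]
Apply Lemmas~\ref{position} and~\ref{wall}. We claim that $F\cap W$ is isotopic to a monotone tangle $\tau$ with arcs $z=r_j(y)e^{i\theta_j(y)}$, where $r_j>0$ and $\theta_j'>0$. Indeed, join the lower ends to the upper ends by any $m$ such spirals, chosen so that over some range of heights they all lie in a small disk revolving about the origin. Generic spirals are disjoint. Any braid can be inserted in the revolving disk, and if it is drawn small enough, the inequalities $\theta_j'>0$ persist. Every isotopy class arises in this way.

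Let $\eta\colon[0,\infty)\to[0,\infty)$ be a smooth unbounded function that vanishes on $[0,1]$ and has positive derivative on $(1,\infty)$. Replace the part of $F_\tau$ over $x\ge0$ by the $m$ disjoint disks
\[
\bigl\{\bigl((r_j(y)+\eta(x))e^{i\theta_j(y)},\ x+iy\bigr):\ x\ge0,\ |y|\le1,\ r_j(y)+\eta(x)\le1\bigr\}.
\]
The result is a smooth surface $F_1$, transverse to $\partial D\times\C$. On the disks $r\,dr\wedge d\theta=r\eta'\theta_j'\,dx\wedge dy\ge0$. Along their boundary arcs in $\partial D\times\C$ the coordinate $y$ is non-decreasing, and hence so is $\theta$. Thus $F_1$ is admissible. These boundary arcs form a copy of $\tau$, transported from $W$ to the ball on the right of $S_0$. So $\partial F_1=L_1$, where $t_1$ is the tangle on the left.

For the other half use spirals with $\theta_j'<0$ and the function $\eta(-x)$. This gives an admissible surface $F_2$ bounded by $L_2$. The surfaces $F_1$ and $F_2$ are diffeomorphic to the two halves of $F$, which meet in $m$ arcs. Since $F$ is admissible too, Lemma~\ref{adm} gives both the quasipositivity of the links $L_i$ and the equality~\eqref{add}.
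\end{proof}

\section{Mutation and sliceness of knots}\label{mutation}

For $m=2$ we can choose $\tau$ to have all three symmetries of the sphere with four marked points.

\begin{proof}[Proof of Theorem~\ref{mut}]
Apply Lemmas~\ref{position} and~\ref{wall}, with crossings to the right at the angles $0,\pi$ and to the left at $\pi/2,3\pi/2$. The two arcs of $F\cap W$ then run from $z=\pm1$ to $z=\pm i$. The space of pairs of distinct points of $D$ is homotopy equivalent to a circle. So the isotopy class of the tangle is determined by the total change of $\arg(z_1-z_2)$. Write this change as $2\kappa$, where $2\kappa\in\pi/2+\pi\Z$. Then $F\cap W$ is isotopic to the double helix
\[
\tau=\Bigl\{z=\pm\frac{1+y^2}{2}\,e^{i\kappa(1+y)},\quad -1\le y\le1\Bigr\}.
\]
Consider the involutions
\[
\rho_1(z,w)=(-z,w),\qquad \rho_2(z,w)=(i\bar z,\bar w),\qquad \rho_3=\rho_1\rho_2 .
\]
They preserve $x$. They also preserve $\tau$; for $\rho_2$ this holds because
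\[
\pi/2-\kappa(1-y)\equiv\kappa(1+y)\pmod\pi .
\]
On $S_0$ they are half-turns that permute the four marked points by the three double transpositions. So they are the three involutions of Conway mutation.

Cut $F_\tau$ along $W$, apply $\rho_j$ to the left half, and glue it back. The result $F^{(j)}$ is smooth, since the product $\tau\times[-1,1]$ is invariant. The map $\rho_1$ preserves $\omega_\varepsilon$ and $d\theta$, so $F^{(1)}$ is admissible. The maps $\rho_2$ and $\rho_3$ change the signs of $\omega_\varepsilon$, $d\theta$, and $dx\wedge dy$. In these cases we reverse the orientation of the left half, and $F^{(j)}$ is again admissible.

The boundaries of the surfaces $F^{(j)}$ are the three mutants of $L$ obtained by regluing the left tangle. The right tangle is treated in the same way. By Lemma~\ref{adm}, each mutant $L'$ is quasipositive and $\chi_s(L')=\chi(F)=\chi_s(L)$.
\end{proof}

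\begin{corollary}\label{genus}
Let $K'$ be obtained from a quasipositive knot $K$ by a sequence of mutations. Then $g_s(K')=g_s(K)$, and the two knots have the same Ozsv\'ath--Szab\'o concordance invariant. If $K$ is slice, then $K'$ is ribbon.
\end{corollary}
\begin{proof}
The Ozsv\'ath--Szab\'o invariant of a quasipositive knot equals its slice genus~\cite{Pl}, and this genus is attained by a ribbon surface.
\end{proof}

Thus a knot fails to be quasipositive as soon as one of its mutants has a different slice genus. For slice knots, Theorem~\ref{split} gives a more detailed test.

\begin{corollary}
Let a sphere meet a slice quasipositive knot in four points. Then there is a rational tangle that closes one side to a two-component ribbon link and the other side to a ribbon knot. Both closures are quasipositive.
\end{corollary}
\begin{proof}
By~\eqref{add}, $\chi_s(L_1)+\chi_s(L_2)=3$. Since we started with a knot, $L_1$ and $L_2$ have at most three components in total. The value of $\chi_s$ never exceeds the number of components. So there are exactly three components, and the ribbon surfaces that realize $\chi_s(L_i)$ consist of disks.
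\end{proof}

The proof of Theorem~\ref{mut} also applies to individual braids.

\begin{corollary}\label{flype}
Let $a_1,a_2\in\langle\sigma_1,\dots,\sigma_{j-1}\rangle$ and $b_1,b_2\in\langle\sigma_j,\dots,\sigma_{k-1}\rangle$. If $a_1b_1a_2b_2$ is quasipositive, then so is $a_2b_1a_1b_2$. In particular, quasipositivity is preserved by the negative flype
\[
\sigma_1^{p}\,b_1\,\sigma_1^{-1}b_2\ \longleftrightarrow\ \sigma_1^{-1}b_1\,\sigma_1^{p}\,b_2,\qquad b_1,b_2\in\langle\sigma_2,\dots,\sigma_{k-1}\rangle .
\]
\end{corollary}
\begin{proof}
Draw the closed braid with $j$ strands to the left of $W$ during $a_1$ and $a_2$, and with $j-1$ strands there during $b_1$ and $b_2$. Give each of the four factors a quarter of the circle. The braid then crosses $\partial W$ as in the proof of Theorem~\ref{mut}, and we can apply Lemma~\ref{wall} to it directly. Rotating the left half by $\rho_1$ interchanges $a_1$ and $a_2$. So $\partial F^{(1)}$ is the closed braid $a_2b_1a_1b_2$, which is quasipositive by Lemma~\ref{adm}.
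\end{proof}

\begin{remark}
Negative flypes can change the transverse type of a closed braid~\cite{BM2}, so Corollary~\ref{flype} does not follow from Theorem~\ref{known}(3). Their possible effect on quasipositivity is discussed in~\cite{HIK}. The Rasmussen invariant is known to be preserved by mutation for all knots~\cite{KWZ}. Together with~\cite{Sh}, this gives the inequality $g_s(K')\ge g_s(K)$ in Corollary~\ref{genus}. The opposite inequality requires a new surface.
\end{remark}

\section{Sharp braids and sharp knots}\label{sharp}

Iida and Suzuki~\cite{IS} recently proved that equality in the classical Bennequin inequality characterizes strongly quasipositive links. The four-dimensional counterpart asks whether the closure of a sharp braid is a quasipositive link; see~\cite[Question~7.3]{EV} and~\cite{HIK}. One can ask for more, namely that the sharp braid itself be quasipositive. For slice knots, Breen and Zupan state these two versions as Conjectures~1.1 and~1.3 of~\cite{BZ}. We show that they are equivalent.

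\begin{theorem}\label{equiv}
Suppose that some sharp braid $\beta$ is not quasipositive. Then there is a sharp braid whose closure $K$ is a knot that is not quasipositive. If $\widehat\beta$ is a slice knot or link, then $K$ can be chosen to be slice.
\end{theorem}

Fix $n\ge3$, and let $G$ be the quotient of the braid group $B_n$ by its center. We need three further results.

\begin{theorem}\label{tools}\leavevmode
\begin{enumerate}
\item \textup{(Hayden~\cite{Ha})} Every quasipositive link is the closure of a quasipositive braid with the minimal number of strands.
\item \textup{(Birman--Menasco~\cite{BM1})} There are finitely many closed $n$-braid diagrams with blocks, each block having fewer than $n$ strands, with the following property. If an $n$-braid is not conjugate to one obtained by filling the blocks of one of these diagrams, then its closure has braid index $n$ and is represented by no other conjugacy class in $B_n$.
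\item \textup{(Andr\'e--Fruchter~\cite{AF})} Consider finitely many finite systems of equations in a parameter $t$ and some unknowns, with coefficients in $G$. If for every $t\in G$ one of the systems has a solution in $G$, then one of them has a solution in the free product $G*\langle t\rangle$.
\end{enumerate}
\end{theorem}

Part~(2) is a consequence of the Markov theorem without stabilization; the diagrams are those of its templates. Part~(3) is proved in~\cite{AF} for acylindrically hyperbolic groups without non-trivial finite normal subgroups, and $G$ is such a group.

\begin{lemma}\label{generic}
Let $\beta\in B_n$ be neither central nor quasipositive, and let $\sigma$ be a conjugate of $\sigma_1$. Then there is a pure braid $p$ such that the closure of $\beta p\sigma p^{-1}$ is not a quasipositive link.
\end{lemma}
\begin{proof}
Put $N=n!$, $e=\wri(\beta)+1$, and $\beta(t)=\beta t^N\sigma t^{-N}$. The braid $t^N$ is pure for every $t\in B_n$. Suppose that all the closures of the braids $\beta(t)$ are quasipositive. By Theorem~\ref{tools}(1) and~(2), each $\beta(t)$ is either quasipositive or conjugate to a filling of one of finitely many diagrams. A braid in a block commutes with the full twist on the strands of that block. Hence, for every $t\in G$, one of finitely many systems of the following two forms is solvable in $G$:
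\begin{gather}
\beta(t)=(v_1\sigma v_1^{-1})\cdots(v_e\sigma v_e^{-1});\label{sys1}\\
v_0\beta(t)v_0^{-1}=c_0v_1c_1\cdots v_lc_l,\qquad [v_i,d_i]=1\quad(1\le i\le l).\label{sys2}
\end{gather}
Here the $v_i$ are unknowns, and $c_i,d_i\in G$ are constants with $d_i\ne1$. System~\eqref{sys1} is omitted if $e<0$. By Theorem~\ref{tools}(3), one of the systems is solvable in $G*\langle t\rangle$.

In this free product the centralizer of $d_i$ lies in $G$. A solution of~\eqref{sys2} would therefore conjugate $\beta(t)$ into $G$. This is impossible, since $\beta(t)$ is a cyclically reduced word of four syllables.

Suppose that~\eqref{sys1} has a solution. The kernel of the projection $G*\langle t\rangle\to\langle t\rangle$ is the free product of the groups $G_j=t^jGt^{-j}$, $j\in\Z$. Each factor on the right of~\eqref{sys1} is conjugate within this kernel to $t^j\sigma t^{-j}$ for exactly one $j$. Let $e_j$ be the number of factors with a given $j$. Projection onto $G_N$ shows that $e_N\ge1$, so $e_0\le\wri(\beta)$. Projection onto $G_0$ shows that $\beta$ is a product of $e_0$ conjugates of $\sigma$ and a power of the full twist. Comparing writhes, we see that this power is non-negative. So $\beta$ is quasipositive, a contradiction.
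\end{proof}

\begin{proof}[Proof of Theorem~\ref{equiv}]
Let $\beta$ have $k$ strands, and regard it as an element of $B_{k+1}$. It is still sharp, and it is not central. It is not quasipositive either: otherwise $\beta\sigma_k$ would be, and then so would the original braid, by Theorem~\ref{known}(3).

The closure now has at least two components. Apply Lemma~\ref{generic} with a half-twist $\sigma$ that joins two of them. This attaches one band and raises the writhe by one, so the new braid is sharp by~\eqref{sb}. Its closure is not quasipositive, and it is not central because it is not pure. Repeat until the closure is a knot $K$. Only bands between different components were used, so $K$ is slice if $\widehat\beta$ is.
\end{proof}

\begin{remark}
The use of the Birman--Menasco templates to obtain uniqueness of braid representatives is due to Malyutin and Netsvetaev~\cite{MN}. Theorem~\ref{tools}(3) extends a theorem of Merzlyakov on free groups.
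\end{remark}

\begin{remark}
We do not settle whether sharpness implies quasipositivity. By Theorem~\ref{equiv}, a positive answer for knots would force every writhe- and strand-preserving move between braids with the same closure to preserve quasipositivity. Corollary~\ref{flype} confirms this for flypes. In the other direction, Corollary~\ref{genus} shows that a knot with a sharp braid representative and a mutant of different slice genus would be a counterexample.
\end{remark}

\end{document}
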